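\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ca}{\mathcal{C}^{\alpha}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\title[Reaction-Diffusion Systems with White Noise]{Global Well-Posedness of a Class of Reaction-Diffusion Systems with Space-Time White Noise in Dimensions Two and Three}
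\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Gray--Scott, Schnakenberg, and Brusselator systems driven by additive space-time white noise on the torus of dimension two or three. These equations are singular. After renormalization, the theory of regularity structures solves them up to a possible explosion time. We prove that, almost surely, there is no explosion. The diffusion coefficients are arbitrary, and no condition is imposed on the size or the sign of the data. In contrast with the $\Phi^4$ model, the cubic term is not coercive. The main tool is a deterministic maximum principle that tolerates errors almost as large as the reaction term, provided that they cancel in the sum of the two equations.
\end{abstract}

\maketitle

\section{Introduction}
\label{S1}

This paper is concerned with the stochastic reaction-diffusion system
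\begin{align}
&\frac{\partial y_1}{\partial t}-d_1\Delta y_1+\gamma y_1y_2^2+a_1y_1+a_2y_2=f_1+\xi_1\quad\text{in }(0,\infty)\times\T^n,\label{E1.1}\\
&\frac{\partial y_2}{\partial t}-d_2\Delta y_2-\gamma y_1y_2^2+b_1y_1+b_2y_2=f_2+\xi_2\quad\text{in }(0,\infty)\times\T^n,\label{E1.2}
\end{align}
with the initial condition $y(0)=y_0$. Here $\T^n$ is the torus of dimension $n=2$ or $3$, the constants $d_1,d_2,\gamma$ are positive, the constants $a_i,b_i,f_i$ are real, and $\xi_1,\xi_2$ are space-time white noises, possibly correlated. The solution is a distribution, so the product $y_1y_2^2$ has no classical meaning. One mollifies the noise at scale $\eps$, replaces $y_1y_2^2$ in both equations by $y_1y_2^2-C_1^\eps y_1-C_2^\eps y_2$ with suitable constants, and lets $\eps\to0$. By \cite{DPD,Hairer,BHZ,CH,BCCH}, this produces a solution up to a random explosion time $T^*$. Our main result, Theorem \ref{T4.2}, states that $T^*=\infty$ almost surely.

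The system contains the Gray--Scott, Schnakenberg, and Brusselator models of pattern formation. The Gray--Scott model with additive noise has been studied in physics by renormalization group methods \cite{HLMP}. The rigorous global results that we know of concern more regular noise. Agresti and Veraar \cite{AV} proved global well-posedness of the Brusselator with transport noise for $n\le3$; see also \cite{Theewis}. Milesis and Salins \cite{MS} treated systems with a triangular control of mass and rougher noise. Agresti, Germ, and Veraar \cite[Example 3.4]{AGV} obtained a local theory for the Gray--Scott model with noise that is not of trace class, and they pointed out that global existence is much harder than for coercive systems. In all these works the solutions are functions and no renormalization is needed. For space-time white noise, global existence appears to have been open both for $n=2$ and for $n=3$.

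When $n=3$, the system is as singular as the dynamic $\Phi^4_3$ model. Global bounds for that model and its relatives \cite{MW,Hoshino,GH,MoW,CG} rest on a coercive nonlinearity, which brings a solution of size $L$ down in a time of order $L^{-2}$. The term $y_1y_2^2$ vanishes on both coordinate axes, so it has no such effect. Global existence without coercivity is known for some two-dimensional singular equations \cite{HR,CFW}. We do not use the methods of those papers.

Our starting point is the analysis by Casas, Chrysafinos, and Mateos \cite[Section 2]{CCM} of the deterministic system with data of arbitrary sign, which they carried out in order to study an optimal control problem. They use two facts. The term $\gamma y_1y_2^2$ is an absorption for $y_1$, whatever the signs of the unknowns are. It also cancels in the equation for $y_1+y_2$, so that a bound for $y_1$ can be transferred to $y_2$. For non-negative solutions this scheme goes back to \cite{HMP}; see also \cite{Pierre}. Additive noise destroys positivity, hence we need the version without signs.

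The scheme does not apply directly. Renormalization preserves the cancellation, but it spoils the absorption. A solution of size $L$ satisfies the first equation only up to an error of order $L^{3-\sigma}$, for some small $\sigma>0$. The maximum principle then gives information only for times shorter than $L^{\sigma-2}$. In Section \ref{S2}, we overcome this by using the equation for the sum twice. Before transferring the bound to the second unknown, we use it to improve the maximum principle for the first one, by an induction on the time scale. This is the main new argument of the paper.

In Section \ref{S3}, we recall the local theory and prove the error estimate just mentioned. The proof adapts to our system the small-scale analysis of Moinat and Weber \cite{MoW}, which is based on the reconstruction and Schauder estimates of \cite{Hairer}. In Section \ref{S4}, the two results are combined to exclude explosion. Section \ref{S5} contains the classical models and examples that show the role of the assumptions.

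\section{Analysis of the deterministic system with an error term}
\label{S2}

Functions on $\T^n$ are identified with periodic functions on $\R^n$. We write $H_i=\partial_t-d_i\Delta$ and $u\vee\lambda=\max\{u,\lambda\}$. In this section, $0<t_1\le T$ and $D=(-\infty,t_1]\times\T^n$. Let
\[
G(\tau,x)=(4\pi d_1\tau)^{-n/2}\ee^{-|x|^2/(4d_1\tau)},\qquad
P_\tau\phi(t,x)=\int_{\R^n}G(\tau,x')\phi(t-\tau,x-x')\dd x'
\]
for $\tau>0$ and bounded $\phi:D\to\R$, and let $P_0\phi=\phi$. Note that $P_\tau$ includes a shift in time. We have $P_\tau P_r=P_{\tau+r}$, and Duhamel's formula for a smooth function reads
\begin{equation}
\phi=P_\tau\phi+\int_0^\tau P_rH_1\phi\dd r.
\label{E2.1}
\end{equation}

\begin{definition}
\label{D2.1}
Given $s,\lambda,\delta>0$, a bounded function $u:D\to\R$ has the property $\cP(s,\lambda,\delta)$ if
\[
u\le P_\tau(u\vee\lambda)+\delta\quad\text{in }D\quad\forall\tau\in[0,s].
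\]
\end{definition}

In this case $u\vee\lambda\le P_\tau(u\vee\lambda)+\delta$ for $\tau\le s$, and iteration gives
\begin{equation}
u\le P_\tau(u\vee\lambda)+\lceil\tau/s\rceil\delta\quad\forall\tau\ge0.
\label{E2.2}
\end{equation}
Thus the error is multiplied by $N$ when the time is multiplied by $N$. The next lemma replaces this factor by a power of $\log N$, at the price of a larger level $\lambda$.

\begin{lemma}
\label{L2.1}
Let $\beta\in\R$, and let $u,v\in C^\infty(D)$ satisfy $|u|\le1$, $|v|\le1$, and
\begin{equation}
H_1u+H_2v=\beta v\quad\text{in }D.
\label{E2.3}
\end{equation}
Let $s,\delta>0$, $\lambda\in(0,1]$, and $N\ge3$ be such that $Ns\le T$ and $4N^{1+n/2}\delta\le\lambda$. Suppose that $u$ has the property $\cP(s,\lambda,\delta)$ and that
\begin{equation}
\int_0^\tau P_r|uv|\dd r\le\delta\tau\quad\text{in }D\quad\forall\tau\ge s.
\label{E2.4}
\end{equation}
Then $u$ has the property $\cP(Ns,3\lambda,C_0\lambda^{-1}\delta\log^3N)$, where $C_0$ depends only on $n$, $d_1$, $d_2$, $\beta$, and $T$.
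\end{lemma}

\begin{proof}
Fix $t_*<t_1$. On $S=[t_*,\min\{t_*+Ns,t_1\}]\times\T^n$ we define
\[
\Psi(t,x)=P_{t-t_*}(u\vee3\lambda)(t,x)+E\log\Big(3+\frac{t-t_*}{s}\Big),\qquad E=C_1\lambda^{-1}\delta\log^2N,
\]
where $C_1\ge16$ will be chosen at the end. The first term of $\Psi$ is the solution of the heat equation with the value $u(t_*)\vee3\lambda$ at time $t_*$. Since $t_*$ is arbitrary and $\log(3+N)\le2\log N$, it suffices to prove that $u\le\Psi$ in $S$.

Suppose that $\kappa=\max_S(u-\Psi)>0$. Let $\bar z=(\bar t,\bar x)$ be a maximum point and set $\bar\tau=\bar t-t_*\le Ns$. If $\bar\tau\le16s$, then \eqref{E2.2} and $E\ge16\delta$ give $u(\bar z)\le\Psi(\bar z)$. Hence $\bar\tau>16s$. We set $\zeta=\Psi+\kappa-u\ge0$ and reach a contradiction in three steps. The constants $C,c>0$ below do not depend on $C_1$.\vspace{2mm}

{\em Step I - The following inequalities hold:}
\begin{equation}
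P_\tau\one_{\{u\le2\lambda\}}(\bar z)\le\frac{2N\delta}{\lambda}\quad\forall\tau\in[0,\bar\tau],\qquad
P_\tau\zeta(\bar z)\le\frac{6\delta}{\lambda}\quad\forall\tau\in[0,2s].
\label{E2.5}
\end{equation}
We have $\Psi+\kappa\ge u\vee3\lambda$ in $S$. Since the logarithmic term increases with $t$,
\begin{equation}
P_\tau(\Psi+\kappa)(\bar z)\le\Psi(\bar z)+\kappa=u(\bar z)\quad\forall\tau\in[0,\bar\tau].
\label{E2.6}
\end{equation}
Let $\phi=\Psi+\kappa-(u\vee\lambda)\ge0$. By \eqref{E2.2} and \eqref{E2.6}, $P_\tau\phi(\bar z)\le\lceil\tau/s\rceil\delta$ for $\tau\le\bar\tau$. Moreover, $\phi\ge\lambda$ where $u\le2\lambda$. Consequently $\zeta=\phi+(\lambda-u)^+\le3\phi/\lambda$, and both inequalities follow.\vspace{2mm}

{\em Step II - Let $g=(4\pi d_1\bar\tau)^{-n/2}$ and $\cE=\{(\tau,x):\tau\ge s,\ G(\tau,x)\ge g\}$. Then}
\begin{equation}
\int_{\cE}\frac{G(\tau,x)}{\tau}\,|v(\bar t-\tau,\bar x-x)|\dd x\dd\tau\le C\lambda^{-1}\delta\log N.
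\label{E2.7}
\end{equation}
Observe that $\tau\le\bar\tau$ on $\cE$. The point is to remove the factor $N$ from the first inequality in \eqref{E2.5}. We claim that
\begin{equation}
u\vee2\lambda\le P_s(u\vee2\lambda)+\delta-\lambda\one_{\{u>2\lambda\}}P_s\one_{\{u\le\lambda\}}\quad\text{in }D.
\label{E2.8}
\end{equation}
This is obvious where $u\le2\lambda$. Where $u>2\lambda$, it follows from $\cP(s,\lambda,\delta)$ and the inequality $u\vee\lambda\le(u\vee2\lambda)-\lambda\one_{\{u\le\lambda\}}$. For $s<\tau\le\bar\tau$, Fubini's theorem gives
\[
P_{\tau-s}\big(\one_{\{u>2\lambda\}}P_s\one_{\{u\le\lambda\}}\big)(\bar z)=\int_{\R^n}\tilde G(\tau,x)\one_{\{u\le\lambda\}}(\bar t-\tau,\bar x-x)\dd x,
\]
where
\[
\tilde G(\tau,x)=\int_{\R^n}G(\tau-s,x')\one_{\{u>2\lambda\}}(\bar t-\tau+s,\bar x-x')\,G(s,x-x')\dd x'\ge0.
\]
Without the characteristic function, the last integral would equal $G(\tau,x)$. Since $G(s,\cdot)\le N^{n/2}g$, we deduce from \eqref{E2.5} that
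\[
\tilde G(\tau,x)\ge G(\tau,x)-N^{n/2}g\,P_{\tau-s}\one_{\{u\le2\lambda\}}(\bar z)\ge G(\tau,x)-\frac g2.
\]
Hence $\tilde G\ge G/2$ on $\cE$. Let
\[
J(\tau)=P_\tau(u\vee2\lambda)(\bar z),\qquad
h(\tau)=\int_{\R^n}(\one_{\cE}G)(\tau,x)\one_{\{u\le\lambda\}}(\bar t-\tau,\bar x-x)\dd x.
\]
Applying $P_{\tau-s}$ to \eqref{E2.8}, we get $\frac\lambda2h(\tau)\le J(\tau)-J(\tau-s)+\delta$. By \eqref{E2.6}, $J\le u(\bar z)$ on $[0,\bar\tau]$. By $\cP(s,\lambda,\delta)$, $J\ge u(\bar z)-\delta$ on $[0,s]$. Therefore
\[
\frac\lambda2\int_s^\tau h\dd r\le\int_{\tau-s}^\tau J\dd r-\int_0^sJ\dd r+(\tau-s)\delta\le\tau\delta\quad\forall\tau\in[s,\bar\tau].
\]
Now we use $|v|\le\lambda^{-1}|uv|+\one_{\{u\le\lambda\}}$ and \eqref{E2.4} to obtain
\[
\int_s^\tau\int_{\R^n}(\one_{\cE}G)(r,x)|v(\bar t-r,\bar x-x)|\dd x\dd r\le\frac{3\delta\tau}{\lambda}\quad\forall\tau\in[s,\bar\tau].
\]
Each interval $[2^js,2^{j+1}s]$ thus contributes at most $6\delta/\lambda$ to \eqref{E2.7}. At most $1+\log_2N$ such intervals are needed, which proves \eqref{E2.7}.\vspace{2mm}

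{\em Step III - Contradiction.} We test \eqref{E2.3} with a function supported in the heat ball $\cE$, as in the proof of the mean value inequality for the heat equation \cite{Watson}. Let $\vartheta$ be smooth and convex, with $\vartheta=0$ on $(-\infty,\frac32]$ and $\vartheta'=1$ on $[2,\infty)$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We set
\[
k(\tau,x)=\chi(\tau/s)\,g\,\vartheta\big(G(\tau,x)/g\big).
\]
This function is smooth, and its support is a compact subset of $\cE\cap\{\tau<\bar\tau\}$. Since $(r-2)^+\le\vartheta(r)\le r$ for $r\ge0$, and $\bar\tau>16s$, we have
\begin{align}
&H_1k=s^{-1}\chi'g\vartheta-d_1g^{-1}\chi\vartheta''|\nabla G|^2\le s^{-1}\chi'(\tau/s)G,\label{E2.9}\\
&\int k\dd x\dd\tau\ge\int_{\bar\tau/8}^{\bar\tau/4}\int_{\R^n}(G-2g)^+\dd x\dd\tau=c\bar\tau,\label{E2.10}
\end{align}
where the last equality follows by scaling. On $\cE$ we have $|x|^2/(4d_1\tau)\le\frac n2\log N$. Hence $|\partial_\tau G|+|\Delta G|+|\nabla G|^2/G\le C\tau^{-1}G\log N$ there. As $g^{-1}\vartheta''(G/g)\le C/G$ and $\tau\le T$, this yields
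\begin{equation}
|H_2k-\beta k|\le C\tau^{-1}G\,\one_{\cE}\log N.
\label{E2.11}
\end{equation}
By \eqref{E2.3}, for $t_*<t\le\bar t$ we have
\[
H_1\zeta=\frac{E}{3s+t-t_*}+H_2v-\beta v\ge\frac{E}{2\bar\tau}+H_2v-\beta v.
\]
We convolve this inequality with $k$ in space and time and evaluate it at $\bar z$. Using $\zeta\ge0$, \eqref{E2.9}--\eqref{E2.11}, \eqref{E2.5}, and \eqref{E2.7}, we find
\[
\frac{cE}{2}\le(H_1k*\zeta)(\bar z)-\big((H_2k-\beta k)*v\big)(\bar z)\le\frac{6\delta}{\lambda}+C\lambda^{-1}\delta\log^2N.
\]
This is false if $C_1$ is large enough.
\end{proof}

\begin{theorem}
\label{T2.1}
Let $\beta_1,\beta_2\in\R$ and $\sigma\in(0,1)$. There exist $\sigma'>0$ and $L_0$, depending only on $\sigma$, $n$, $d_i$, $\beta_i$, $\gamma$, and $T$, with the following property. Let $L\ge L_0$, and let $p,q\in C^\infty(D)$ vanish for $t\le0$ and satisfy $|p|\le2L$, $|q|\le2L$, and
\begin{align}
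&|H_1p+\gamma pq^2|\le L^{3-\sigma}\quad\text{in }D,\label{E2.12}\\
&(H_1+\beta_1)p+(H_2+\beta_2)q=0\quad\text{in }D.\label{E2.13}
\end{align}
Then $|p|+|q|\le L^{1-\sigma'}$ in $D$.
\end{theorem}

\begin{proof}
Throughout the proof $L$ is large. We set $(u,v)=(2L)^{-1}\ee^{\beta_1t-|\beta_1|T}(p,q)$. Then $|u|\le1$, $|v|\le1$, the equation \eqref{E2.3} holds with $\beta=\beta_1-\beta_2$, and
\begin{equation}
|H_1u+\Gamma(t)L^2uv^2|\le CL^{2-\sigma}
\label{E2.14}
\end{equation}
for a function $\Gamma$ such that $0<c\le\Gamma\le C$.\vspace{2mm}

{\em Step I - The smallest time scale.} Let $s_0=L^{\sigma/2-2}$ and $\delta_0=L^{-\sigma/5}$. By \eqref{E2.14}, $H_1u\le CL^{2-\sigma}$ where $u>0$. The maximum principle gives $u\le P_\tau u^++C\tau L^{2-\sigma}$. Hence $u$ has the property $\cP(s_0,\lambda,\delta_0)$ for every $\lambda>0$.

We also have $H_1(u^2)\le-cL^2u^2v^2+CL^{2-\sigma}$. Applying \eqref{E2.1} to $u^2$, we get
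\[
\frac1{s_0}\int_0^{s_0}P_r(u^2v^2)\dd r\le\frac{C}{L^2s_0}+CL^{-\sigma}\le CL^{-\sigma/2}.
\]
By the Cauchy--Schwarz inequality, $\int_0^{s_0}P_r|uv|\dd r\le CL^{-\sigma/4}s_0$ in $D$. The semigroup property then gives \eqref{E2.4} with $s=s_0$ and $\delta=\delta_0$. A fortiori, it holds for all larger $s$ and $\delta$.\vspace{2mm}

{\em Step II - Estimate of $u$.} We fix an integer $m\ge20(n+2)/\sigma$ and define, for $0\le j\le m$,
\[
N=(T/s_0)^{1/m},\quad\lambda_0=L^{-\sigma/(20m)},\quad s_j=N^js_0,\quad\lambda_j=3^j\lambda_0,\quad\delta_j=\lambda_0^{-2j}\delta_0.
\]
For large $L$ we have $3\le N\le L^{2/m}$, $\lambda_j\le1$, $\delta_j\le L^{-\sigma/10}$, and
\[
4N^{1+n/2}\delta_j\le4L^{-\sigma/20}\le\lambda_j,\qquad C_0\lambda_j^{-1}\log^3N\le\lambda_0^{-2}.
\]
By Lemma \ref{L2.1} and induction, $u$ has the property $\cP(s_j,\lambda_j,\delta_j)$ for $0\le j\le m$. Since $s_m=T$ and $u=0$ for $t\le0$, we conclude that $u\le\lambda_m+\delta_m$. The pair $(-p,-q)$ satisfies the same assumptions as $(p,q)$. Hence $|u|\le C\lambda_0$.\vspace{2mm}

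{\em Step III - Estimate of $v$.} The sum $w=u+v$ vanishes for $t\le0$ and solves
\[
H_2w-\beta w=(d_1-d_2)\Delta u-\beta u.
\]
From $|H_1u|\le CL^2$ we get $|\nabla u|\le CL^2$. Therefore
\[
\|\ee^{\tau d_2\Delta}\Delta u(t)\|_{L^\infty}\le C\min\{\lambda_0\tau^{-1},L^2\tau^{-1/2}\}.
\]
We split Duhamel's integral at $\tau=L^{-6}$ and obtain $|w|\le C(L^{-1}+\lambda_0\log L)$. Thus $|p|+|q|\le CL\lambda_0\log L$, and the theorem holds with $\sigma'=\sigma/(40m)$.
\end{proof}

\section{Analysis of the renormalized system}
\label{S3}

In this section, we define the solution of \eqref{E1.1}--\eqref{E1.2} and estimate it on small scales. We denote by $\Ca$ the closure of the smooth functions in the Besov space $B^\alpha_{\infty,\infty}(\T^n)$.

\begin{assumption}
\label{A3.1}
We assume that $n\in\{2,3\}$, $d_1,d_2,\gamma>0$, and $a=(a_1,a_2)$, $b=(b_1,b_2)$, $f=(f_1,f_2)$ belong to $\R^2$. The noises $\xi_1,\xi_2$ are linear combinations, with constant coefficients, of two independent space-time white noises on $\R\times\T^n$. Finally, $y_0\in(\Ca)^2$ for some $\alpha\in(-\frac23,-\frac12)$.
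\end{assumption}

For $z=(t,x)$ we set $|z|=\max\{|t|^{1/2},|x|\}$ and
\[
Q_\ell(z)=\{z':|z'-z|\le\ell,\ t'\le t\},\qquad
\varphi_z^\ell(z')=\ell^{-n-2}\varphi\Big(\frac{t'-t}{\ell^2},\frac{x'-x}{\ell}\Big).
\]
Let $\cB$ be the set of smooth functions supported in $\{|z|\le1\}$ with $\|\varphi\|_{C^3}\le1$. Let $\cB_-$ consist of those supported in $Q_1(0)$. The bracket $\langle\cdot,\cdot\rangle$ and the convolution $*$ refer to $\R^{1+n}$.

Let $\xi^\eps=\xi*\varrho_0^\eps$, where $\varrho$ is smooth, even, compactly supported, and has integral one. Let $K_i$ be a truncation of the fundamental solution of $H_i$, as in \cite{Hairer}. It has compact support, it vanishes for $t<0$, and $H_i(K_i*\phi)=\phi+R_i*\phi$ with $R_i\in C_c^\infty(\R^{1+n})$. We write $F(y)=\gamma y_1y_2^2$ and define, omitting the index $\eps$,
\begin{align*}
&X_i=K_i*\xi_i^\eps,\qquad\hat F(y)=F(y)-\gamma\E[X_2^2]y_1-2\gamma\E[X_1X_2]y_2,\\
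&W=\hat F(X),\qquad A=\nabla\hat F(X),\qquad B=\nabla^2F(X),\\
&Z_i=(-1)^iK_i*W,\qquad Y_{ij}=(-1)^iK_i*A_j.
\end{align*}
These random fields are smooth and stationary, and the entries of $B$ are linear in $X$. Let $c^\eps=\E[Y^\top A]\in\R^2$ if $n=3$, and $c^\eps=0$ if $n=2$. With $F^\eps(y)=\hat F(y)-c^\eps\cdot y$, the renormalized system is
\begin{equation}
\left\{\begin{array}{l}
H_1y_1+F^\eps(y)+a\cdot y=f_1+\xi_1^\eps,\\
H_2y_2-F^\eps(y)+b\cdot y=f_2+\xi_2^\eps.
\end{array}\right.
\label{E3.1}
\end{equation}
We denote by $y^\eps$ its maximal solution with $y^\eps(0)=y_0$. It is smooth for $t>0$.

We need three products that depend on a base point $z$:
\[
\Pi^1_z=X\otimes(Z-Z(z)),\quad\Pi^2_z=(Y-Y(z))^\top A-c^\eps,\quad\Pi^3_z=A\cdot(Z-Z(z))-c^\eps\cdot X.
\]
For a family $\Pi=(\Pi_z)$, or a single function, let $[\Pi]_r$ be the supremum of $\ell^r|\langle\Pi_z,\varphi_z^\ell\rangle|$ over $z\in[0,T]\times\R^n$, $\ell\in(0,1]$, and $\varphi\in\cB$. Let $\|\cdot\|_r$ be the H\"older norm of order $r$ on $[0,T]\times\R^n$ for the distance $|z-z'|$, and $\|\cdot\|_0$ the supremum norm on that set. We set
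\begin{align*}
\cN_T^\eps={}&[X]_{3/5}+[A]_{11/10}+[W]_{8/5}+[\Pi^1]_{1/10}+[\Pi^2]_{1/10}+[\Pi^3]_{3/5}\\
&+\|Z\|_{2/5}+\|Y\|_{9/10}+\sup_{0\le t\le T}\|X(t)\|_{\Ca}+\sum_{i=1}^2\|R_i*(\xi_i^\eps,W,A)\|_0.
\end{align*}
The following known result is the only probabilistic input of the paper.

\begin{theorem}[\cite{DPD,Hairer,BHZ,CH,HS,BCCH}]
\label{T3.1}
Under Assumption \ref{A3.1}, there exist a random time $T^*\in(0,\infty]$ and a random element $y\in C([0,T^*);\Ca)^2$, independent of $\varrho$, such that every sequence $\eps\to0$ has a subsequence along which the following holds almost surely.
\begin{enumerate}
\item[(i)] $\sup_\eps\cN_T^\eps<\infty$ for every $T<\infty$.
\item[(ii)] For every $t<T^*$, $y^\eps$ exists on $[0,t]$ for small $\eps$ and converges to $y$ in $C([0,t];\Ca)^2$. Moreover, $y^\eps-X$ converges uniformly on compact subsets of $(0,T^*)\times\T^n$.
\item[(iii)] If $T^*<\infty$, then $\limsup_{t\to T^*}\|y(t)\|_{\Ca}=\infty$.
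\end{enumerate}
\end{theorem}

We call $y$ the renormalized solution of \eqref{E1.1}--\eqref{E1.2}. Let us indicate how the statement is read from the references. For $n=3$, the regularity structure is that of the $\Phi^4_3$ model with edges labeled by the components, and the noise has degree $-\frac52-\kappa$ with $0<\kappa\le\frac1{50}$ small. The quantities $X,A,W,\Pi^1,\Pi^2,\Pi^3$ and the increments of $Z$ and $Y$ are linear combinations of components of the BPHZ model \cite{BHZ}. This model converges in probability \cite{CH,HS}, and so does the Gaussian process $X$ in $C([0,T];\Ca)^2$. This gives (i). The maximal solution depends continuously on these data \cite[Theorem 7.8 and Section 9.4]{Hairer}, and for smooth noise it solves \eqref{E3.1} by \cite{BCCH}. The function $y^\eps-X$ is the coefficient of the unit in its local expansion. This gives (ii) and (iii). For $n=2$, the fields $X,A,W$ converge in every H\"older space of negative order. The products $\Pi^j$ are then classical, and the argument of \cite{DPD} applies.

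Now let $y$ be any smooth solution of \eqref{E3.1} and set $\eta=y-X$. Taylor's formula gives $F^\eps(y)=F(\eta)+\mu$ with
\[
\mu=W+A\cdot\eta+\tfrac12B[\eta,\eta]-c^\eps\cdot(X+\eta).
\]
Consequently,
\begin{equation}
\left\{\begin{array}{ll}
H_1\eta_1+F(\eta)+\mu+a\cdot\eta=g_1,\quad&g_1=f_1-a\cdot X-R_1*\xi_1^\eps,\\
H_2\eta_2-F(\eta)-\mu+b\cdot\eta=g_2,&g_2=f_2-b\cdot X-R_2*\xi_2^\eps.
\end{array}\right.
\label{E3.2}
\end{equation}
The singular term $\mu$ cancels in the sum of these equations. The next theorem shows that, if $|\eta|\le L$, then $\mu$ is much smaller than $L^3$ on scales slightly below $1/L$.

\begin{theorem}
\label{T3.2}
For all $T>0$ and $M\ge1$ there exist $\theta\in(0,\frac1{10}]$ and $C$, independent of $\eps$, with the following property. Suppose that $\cN_T^\eps\le M$, that $\eta$ is a smooth solution of \eqref{E3.2} on $[t_0,t_1]\times\T^n$ with $[t_0,t_1]\subset[0,T]$, and that $|\eta|\le L$ with $L\ge1$. Then, for every $z=(t,x)$ with $t_0+L^{-2}\le t\le t_1$ and every $\ell\in(0,\theta/L]$,
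\begin{align}
|\eta(z')-\eta(z)|&\le CL(L\ell)^{2/5}\quad\forall z'\in Q_\ell(z),\label{E3.3}\\
|\langle\mu,\varphi_z^\ell\rangle|&\le C\ell^{-13/5}\quad\forall\varphi\in\cB_-.\label{E3.4}
\end{align}
\end{theorem}

\begin{proof}
We define
\begin{align*}
&U_z(z')=\eta(z')-\eta(z)-[Z(z')-Z(z)]-[Y(z')-Y(z)]\eta(z),\\
&\nu(z)=\nabla_{x'}U_z(z')|_{z'=z},\qquad V_z(z')=U_z(z')-\nu(z)(x'-x).
\end{align*}
Let $\theta\in(0,\frac1{10}]$. For $t_0<t\le t_1$ we set $\rho(z)=\min\{\theta/L,\frac1{10}\sqrt{t-t_0}\}$, and we define
\[
\Lambda=L+\sup_z\ \sup_{z'\in Q_{\rho(z)}(z)\setminus\{z\}}\Big(\frac{\rho(z)}{|z'-z|}\Big)^{5/4}|V_z(z')|.
\]
This number is finite because all the functions are smooth. We shall prove that $\Lambda\le CL$ if $\theta$ is small. Until $\theta$ is chosen, the constants $C$ do not depend on it.

We fix $\hat z=(\hat t,\hat x)$ with $t_0<\hat t\le t_1$, and write $\rho=\rho(\hat z)$ and $S=[\hat t-9\rho^2,\hat t]\times\R^n$. Note that $\rho\le\theta$, $L\rho\le\theta$, and $\rho/2\le\rho(z)\le\rho$ on $S$.\vspace{2mm}

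{\em Step I - Estimates of the increments.} Let $z,z'\in S$ with $t'\le t$ and $d=|z'-z|\le8\rho$. We write $\delta\eta=\eta(z')-\eta(z)$, and we define $\delta Z$ and $\delta\nu$ in the same way. Clearly $|U_z(z')|\le CL$. Evaluating $V_z$ at the points $z+(0,\rho(z)e)$, where $e$ is a unit vector, we get $|\nu(z)|\le C\Lambda/\rho$. It follows that
\begin{equation}
|V_z(z')|\le C\Lambda\Big(\frac d\rho\Big)^{5/4},\quad
|\delta\eta-\delta Z|\le C\Lambda\Big(\frac d\rho\Big)^{9/10},\quad
|\delta\eta|\le C\Lambda\Big(\frac d\rho\Big)^{2/5}.
\label{E3.5}
\end{equation}
Indeed, the first inequality comes from the definition of $\Lambda$ if $d\le\rho(z)$, and from the bounds for $U_z$ and $\nu$ otherwise. The other two follow from the first and the H\"older bounds for $Y$ and $Z$.

If $d\le4\rho$ and $z''=z'+(0,de)$, we have the identity
\[
V_z(z'')-V_z(z')-V_{z'}(z'')=[Y(z'')-Y(z')]\delta\eta+d\,(\delta\nu)e.
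\]
Moreover, $|\delta\eta|^2\le2|\delta Z|^2+2|\delta\eta-\delta Z|^2$ and $|\delta\eta-\delta Z|\le CL$. Thus, for $d\le4\rho$,
\begin{equation}
|\delta\nu|\le\frac{C\Lambda}{\rho}\Big(\frac d\rho\Big)^{1/4},\qquad
|\delta\eta|^2\le CL\Lambda\Big(\frac d\rho\Big)^{4/5}.
\label{E3.6}
\end{equation}

{\em Step II - For $z\in Q_\rho(\hat z)$, $\ell\le2\rho$, and $\varphi\in\cB_-$,}
\begin{equation}
|\langle\mu-W-A\cdot\eta(z),\varphi_z^\ell\rangle|\le C\Lambda\rho^{-1}\ell^{-3/5}.
\label{E3.7}
\end{equation}
We approximate $\mu$ near $z$ by the function
\begin{align*}
\Phi_z={}&W+A\cdot\eta(z)+\Pi_z^3+\Pi_z^2\cdot\eta(z)+A\cdot\nu(z)(\,\cdot-x)\\
&+\tfrac12B[\eta(z),\eta(z)]+B[\eta(z),Z-Z(z)].
\end{align*}
It satisfies $\Phi_z(z)=\mu(z)$. A direct computation gives
\begin{align*}
\Phi_{z'}-\Phi_z={}&A\cdot V_z(z')+A\cdot(\delta\nu)(\,\cdot-x')+\Pi^2_{z'}\cdot\delta\eta+B[\delta\eta,Z-Z(z')]\\
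&+B[\eta(z),\delta\eta-\delta Z]+\tfrac12B[\delta\eta,\delta\eta].
\end{align*}
Let $z,z'\in S$ with $t'\le t$ and $|z'-z|\le r\le4\rho$, and let $\psi\in\cB$. We estimate these six terms in consecutive pairs, using \eqref{E3.5}, \eqref{E3.6}, and $L\le1/\rho$:
\begin{align}
|\langle\Phi_{z'}-\Phi_z,\psi_{z'}^r\rangle|
&\le C\Lambda\Big[r^{-\frac{11}{10}}\Big(\frac r\rho\Big)^{\frac54}+r^{-\frac1{10}}\Big(\frac r\rho\Big)^{\frac25}+Lr^{-\frac35}\Big(\frac r\rho\Big)^{\frac45}\Big]\notag\\
&\le C\Lambda\rho^{-8/5}(r/\rho)^{3/20}.\label{E3.8}
\end{align}

The next argument is a version of the reconstruction theorem \cite[Theorem 3.10]{Hairer}. Let $z$, $\ell$, $\varphi$ be as in \eqref{E3.7} and put $\phi=\varphi_z^\ell$, whose support lies in $S$. Fix a smooth partition of unity of $\R^{1+n}$ that consists of the lattice translates of one non-negative function with support of diameter at most one. For $j\ge1$, let $\{\chi_{j,m}\}_m$ be its parabolic dilation by the factor $2^{-j}\ell$. We choose $z_{j,m}$ in the support of $\phi\chi_{j,m}$ whenever this function is not zero. For $j=0$ we take the single function $1$ and the point $z$. Let $I_j=\sum_m\langle\Phi_{z_{j,m}},\phi\chi_{j,m}\rangle$. Then $I_0=\langle\Phi_z,\phi\rangle$, and $I_j\to\langle\mu,\phi\rangle$ by continuity. Furthermore,
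\[
I_{j+1}-I_j=\sum_{m,m'}\langle\Phi_{z_{j+1,m'}}-\Phi_{z_{j,m}},\phi\chi_{j,m}\chi_{j+1,m'}\rangle.
\]
This sum has at most $C2^{j(n+2)}$ non-zero terms. In each of them the base points are at distance at most $r=2^{1-j}\ell$. The test function has the form $C2^{-j(n+2)}\psi_{z'}^r$, where $\psi\in\cB$ and $z'$ is the earlier base point. By \eqref{E3.8}, $|I_{j+1}-I_j|\le C\Lambda\rho^{-8/5}2^{-3j/20}$. Hence
\[
|\langle\mu-\Phi_z,\phi\rangle|\le C\Lambda\rho^{-8/5}\le C\Lambda\rho^{-1}\ell^{-3/5}.
\]
On the other hand, the definition of $\cN^\eps_T$ gives
\[
|\langle\Phi_z-W-A\cdot\eta(z),\phi\rangle|\le C\big(L^2\ell^{-3/5}+\Lambda\rho^{-1}\ell^{-1/10}\big).
\]
Since $L^2\le\Lambda/\rho$, the last two inequalities prove \eqref{E3.7}.\vspace{2mm}

{\em Step III - For $z'\in Q_\rho(\hat z)$ and $d=|z'-\hat z|$,}
\begin{equation}
|V_{\hat z}(z')|\le C(L+\theta^{2/5}\Lambda)(d/\rho)^{5/4}.
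\label{E3.9}
\end{equation}
By \eqref{E3.2}, the first component of $U_z$ solves
\[
H_1U_{z,1}=-[\mu-W-A\cdot\eta(z)]-F(\eta)-a\cdot\eta+g_1+R_1*[W+A\cdot\eta(z)],
\]
and the second one solves an analogous equation. We use \eqref{E3.7}, $\rho\le\theta$, and $L^3\le\theta^2\Lambda\rho^{-2}$. For $z\in Q_\rho(\hat z)$, $\ell\le2\rho$, and $\varphi\in\cB_-$, we obtain
\begin{equation}
|\langle H_iU_{z,i},\varphi_z^\ell\rangle|\le C(\Lambda\rho^{-1}\ell^{-3/5}+L^3)\le C\theta^{2/5}\Lambda\,\ell^{-2}(\ell/\rho)^{5/4}.
\label{E3.10}
\end{equation}

Fix $i$ and write $U=U_{\hat z,i}$ and $\ell_j=2^{-j}\rho$. We cut off the fundamental solution of $H_i$ at scale $\rho$ and decompose it dyadically. This gives
\[
U=\tilde k_0^{\rho}*U+\sum_{j\ge0}u_j\quad\text{on }Q_\rho(\hat z),\qquad u_j=\ell_j^2\,k_0^{\ell_j}*H_iU,
\]
where $k$ and $\tilde k$ are fixed smooth functions supported in $\{|z|\le1,\ t\ge0\}$. The series converges uniformly together with its spatial gradient. For a function $\phi$, let
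\[
\mathcal R\phi=\phi(z')-\phi(\hat z)-\nabla\phi(\hat z)\cdot(x'-\hat x).
\]
Then $V_{\hat z,i}(z')=\mathcal RU$ and $|\mathcal R\phi|\le Cd^2\sup_{Q_d(\hat z)}(|\partial_t\phi|+|\nabla^2\phi|)$. Since $|U|\le CL$, we get $|\mathcal R(\tilde k_0^\rho*U)|\le CL(d/\rho)^2$.

If $\ell_j\ge d$, we apply \eqref{E3.10} with $z=\hat z$ and $\ell=2\ell_j$ to find
\[
|\mathcal Ru_j|\le C\theta^{2/5}\Lambda(d/\ell_j)^2(\ell_j/\rho)^{5/4}.
\]
If $\ell_j<d$, we estimate the three terms of $\mathcal Ru_j$ separately. For $u_j(\hat z)$ and $\nabla u_j(\hat z)$ we use \eqref{E3.10} at $\hat z$. For $u_j(z')$ we use \eqref{E3.10} at $z'$, \eqref{E3.5}, and the identity
\[
H_iU_{\hat z,i}-H_iU_{z',i}=(-1)^i(A+R_i*A)\cdot[\eta(z')-\eta(\hat z)].
\]
The result is
\[
|\mathcal Ru_j|\le C\theta^{2/5}\Lambda(d/\ell_j)(\ell_j/\rho)^{5/4}+C\Lambda\ell_j^{9/10}(d/\rho)^{2/5}.
\]
We sum these geometric series. Since $d^{9/10}(d/\rho)^{2/5}\le\theta^{9/10}(d/\rho)^{5/4}$, we obtain \eqref{E3.9}.\vspace{2mm}

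{\em Step IV - Conclusion.} As $\hat z$ is arbitrary, \eqref{E3.9} gives $\Lambda\le CL+C\theta^{2/5}\Lambda$. We fix $\theta$ so small that $C\theta^{2/5}\le\frac12$. Then $\Lambda\le CL$. If $t\ge t_0+L^{-2}$, then $\rho(z)=\theta/L$, and \eqref{E3.3} follows from \eqref{E3.5}. Finally, \eqref{E3.7} and $L\le1/\ell$ give
\[
|\langle\mu,\varphi_z^\ell\rangle|\le C(\ell^{-8/5}+L\ell^{-11/10}+L^2\ell^{-3/5})\le C\ell^{-13/5}.\qedhere
\]
\end{proof}

\section{Global existence of the renormalized solution}
\label{S4}

We first prove a pathwise bound that is uniform with respect to the mollification.

\begin{theorem}
\label{T4.1}
For all $T>0$ and $M\ge1$ there exists $C_{M,T}$, independent of $\eps$, with the following property. Suppose that $\cN_T^\eps\le M$, $t_0\ge0$, and $t_0+\frac1M\le t_1\le T$. If $\eta$ is a smooth solution of \eqref{E3.2} on $[t_0,t_1]\times\T^n$ and $|\eta|\le M$ on $[t_0,t_0+\frac1M]\times\T^n$, then $|\eta|\le C_{M,T}$ on $[t_0,t_1]\times\T^n$.
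\end{theorem}

\begin{proof}
Let $L=\max|\eta|$. The constants below depend only on $M$, $T$, and the coefficients. We may assume that $L$ exceeds any given such constant. In particular, $L>M$, $L^{-2}<\frac1{2M}$, and $\ell=L^{-9/8}\le\theta/L$.\vspace{2mm}

{\em Step I - Mollification.} Fix a smooth function $\psi\ge0$ with integral one and support in $Q_1(0)$. For $t_0+L^{-2}\le t\le t_1$ we write $\bar\phi(z)=\langle\phi,\psi_z^\ell\rangle$. Theorem \ref{T3.2} gives
\begin{equation}
|\bar\eta-\eta|\le CL^{19/20},\qquad|\overline{F(\eta)}-F(\bar\eta)|\le CL^{3-1/20},\qquad|\bar\mu|\le CL^{3-3/40}.
\label{E4.1}
\end{equation}
We also have $|\bar g_1|\le C\ell^{-3/5}\le CL$. Set $\beta_i=a_i+b_i$. We mollify the first equation of \eqref{E3.2} and the sum of both equations, and obtain
\begin{equation}
|H_1\bar\eta_1+F(\bar\eta)|\le CL^{3-1/20},\qquad(H_1+\beta_1)\bar\eta_1+(H_2+\beta_2)\bar\eta_2=\bar g_1+\bar g_2.
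\label{E4.2}
\end{equation}

{\em Step II - Removal of the data.} Let $\chi(t)\in[0,1]$ be smooth, with $\chi=0$ for $t\le t_0+\frac1{2M}$, $\chi=1$ for $t\ge t_0+\frac1M$, and $|\chi'|\le4M$. Let $\omega$ be the solution of
\[
(H_2+\beta_2)\omega=\chi(\bar g_1+\bar g_2)+\chi'(\bar\eta_1+\bar\eta_2),\qquad\omega=0\ \text{ for }t\le t_0.
\]
We have $\|g_i(t)\|_{\Ca}\le C$, and $|\bar\eta|\le M$ on the support of $\chi'$. Hence the right-hand side is bounded in $\Ca$, uniformly in time. Since $\|\ee^{\tau d_2\Delta}\phi\|_{L^\infty}\le C\tau^{\alpha/2}\|\phi\|_{\Ca}$ for $\tau\le T$, it follows that $|\omega|\le C$. We define
\[
p=\chi\bar\eta_1,\qquad q=\chi\bar\eta_2-\omega,
\]
and extend these functions by zero to $(-\infty,t_1]\times\T^n$. They are smooth, they are bounded by $2L$, and they satisfy \eqref{E2.13} by \eqref{E4.2}. Moreover,
\[
H_1p+\gamma pq^2=\chi[H_1\bar\eta_1+F(\bar\eta)]+\chi'\bar\eta_1+[F(p,q)-\chi F(\bar\eta)].
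\]
The last two terms are bounded by $C$ for $t\le t_0+\frac1M$, and by $CL^2$ for later times. Hence \eqref{E2.12} holds with $\sigma=\frac1{30}$.\vspace{2mm}

{\em Step III - Conclusion.} Theorem \ref{T2.1} gives $|p|+|q|\le L^{1-\sigma'}$. Since $L>M$, the maximum of $|\eta|$ is attained at a point where $\chi=1$. At this point, \eqref{E4.1} yields
\[
L\le L^{1-\sigma'}+C+CL^{19/20}.
\]
Therefore $L$ is bounded by a constant.
\end{proof}

\begin{theorem}
\label{T4.2}
Under Assumption \ref{A3.1}, the renormalized solution of \eqref{E1.1}--\eqref{E1.2} is global, that is, $T^*=\infty$ almost surely. The solutions $y^\eps$ of \eqref{E3.1} are also global, and $y^\eps\to y$ in probability in $C([0,T];\Ca)^2$ for every $T<\infty$.
\end{theorem}

\begin{proof}
We take a subsequence and a realization of the noise for which (i)--(iii) of Theorem \ref{T3.1} hold. Suppose that $T^*<\infty$, and set $T=T^*$ and $t_0=T^*/4$. By (i) and (ii), there exists $M\ge\max\{1,4/T^*\}$ such that, for all small $\eps$,
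\[
\cN_T^\eps\le M\quad\text{and}\quad|y^\eps-X|\le M\ \text{ on }[T^*/4,T^*/2]\times\T^n.
\]
Let $t_1\in(T^*/2,T^*)$. For small $\eps$, the solution $y^\eps$ exists on $[0,t_1]$, and Theorem \ref{T4.1} gives $\|y^\eps(t_1)\|_{\Ca}\le M+C\,C_{M,T}$. By (ii), $y(t_1)$ satisfies the same bound. This bound does not depend on $t_1$, which contradicts (iii). Hence $T^*=\infty$ almost surely.

For fixed $\eps$, the quantity $\cN_T^\eps$ is finite. Theorem \ref{T4.1} then shows that $y^\eps$ stays bounded as $t$ approaches any finite positive time, so $y^\eps$ is global. Finally, by (ii), every sequence $\eps\to0$ has a subsequence along which $y^\eps\to y$ almost surely in $C([0,T];\Ca)^2$. This is equivalent to convergence in probability.
\end{proof}

\begin{remark}
A finite change of the renormalization constants replaces $(a,b)$ by $(a+h,b-h)$ for some $h\in\R^2$. Since $a$ and $b$ are arbitrary, Theorem \ref{T4.2} covers every such choice.
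\end{remark}

\section{Examples}
\label{S5}

\paragraph{Example 1} Let $\mathsf a,\mathsf b>0$. The three classical models correspond to the following coefficients:
\[
\begin{array}{l|cccc}
&\gamma&a&b&f\\\hline
\text{Gray--Scott}&1&(\mathsf a,0)&(0,\mathsf a+\mathsf b)&(\mathsf a,0)\\
\text{Schnakenberg}&\gamma&(0,0)&(0,\gamma)&(\gamma\mathsf b,\gamma\mathsf a)\\
\text{Brusselator}&1&(0,-\mathsf b)&(0,\mathsf b+1)&(0,\mathsf a)
\end{array}
\]
Theorem \ref{T4.2} applies to each of them for all $d_1,d_2>0$. This includes the regime $d_1\gg d_2$, in which Turing patterns appear.

If $n=3$ and $\xi_1,\xi_2$ are independent, let $\Sigma_i(z)=\E[X_i(z)X_i(0)]$. Wick's theorem gives
\[
F^\eps(y)=\gamma y_1y_2^2-\Big(\gamma\Sigma_2(0)-2\gamma^2\int K_1\Sigma_2^2\dd z\Big)y_1-\Big(4\gamma^2\int K_2\Sigma_1\Sigma_2\dd z\Big)y_2.
\]
For $\xi_2\ne0$, the constant $\Sigma_2(0)$ is of order $\eps^{-1}$. The first equation of \eqref{E3.1} thus contains a linear growth term with a divergent rate. For this reason, the deterministic estimates applied to \eqref{E3.1} are not uniform in $\eps$.

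\paragraph{Example 2} Both structural facts are needed in Theorem \ref{T2.1}. Let $\beta_1=\beta_2=0$ and $t_1=T$, and let $\chi(t)$ increase smoothly from $0$, for $t\le0$, to $1$ at $t=T$. The pair $(p,q)=(L\chi,0)$ satisfies \eqref{E2.12} for large $L$, but not \eqref{E2.13}. The pair $(p,q)=(L\chi,-L\chi)$ satisfies \eqref{E2.13}, but not \eqref{E2.12}. The conclusion fails in both cases.

\paragraph{Example 3} The bound in Theorem \ref{T4.1} must depend on the initial data. If $a+b=0$, the spatial mean of $y_1(t)+y_2(t)$ equals its initial value, plus $(f_1+f_2)t$, plus a multiple of a Brownian motion that does not depend on $y_0$. Hence, unlike the $\Phi^4_3$ model \cite{MW}, the system does not come down from infinity.

\begin{thebibliography}{99}

\bibitem{AGV} A.~Agresti, F.~Germ, and M.~Veraar, \emph{An optimal local theory for reaction-diffusion equations driven by non-trace-class noise}, arXiv:2606.07417 (2026).

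\bibitem{AV} A.~Agresti and M.~Veraar, \emph{Reaction-diffusion equations with transport noise and critical superlinear diffusion: global well-posedness of weakly dissipative systems}, SIAM J. Math. Anal. \textbf{56} (2024); arXiv:2301.06897.

\bibitem{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev, and M.~Hairer, \emph{Renormalising SPDEs in regularity structures}, J. Eur. Math. Soc. \textbf{23} (2021), 869--947.

\bibitem{BHZ} Y.~Bruned, M.~Hairer, and L.~Zambotti, \emph{Algebraic renormalisation of regularity structures}, Invent. Math. \textbf{215} (2019), 1039--1156.

\bibitem{CCM} E.~Casas, K.~Chrysafinos, and M.~Mateos, \emph{Optimal control of a class of reaction-diffusion systems with pointwise state constraints}, arXiv:2610.08114 (2026).

\bibitem{CH} A.~Chandra and M.~Hairer, \emph{An analytic BPHZ theorem for regularity structures}, arXiv:1612.08138 (2016).

\bibitem{CFW} A.~Chandra, G.~de~Lima~Feltes, and H.~Weber, \emph{A priori bounds for 2-d generalised parabolic Anderson model}, preprint (2024).

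\bibitem{CG} I.~Chevyrev and M.~Gubinelli, \emph{Large field problem in coercive singular PDEs}, preprint (2025).

\bibitem{DPD} G.~Da~Prato and A.~Debussche, \emph{Strong solutions to the stochastic quantization equations}, Ann. Probab. \textbf{31} (2003), 1900--1916.

\bibitem{GH} M.~Gubinelli and M.~Hofmanov\'a, \emph{Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space}, Comm. Math. Phys. \textbf{368} (2019), 1201--1266.

\bibitem{Hairer} M.~Hairer, \emph{A theory of regularity structures}, Invent. Math. \textbf{198} (2014), 269--504.

\bibitem{HR} M.~Hairer and T.~Rosati, \emph{Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise}, Ann. PDE \textbf{10} (2024); arXiv:2301.11059.

\bibitem{HS} M.~Hairer and R.~Steele, \emph{The BPHZ theorem for regularity structures via the spectral gap inequality}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

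\bibitem{HLMP} D.~Hochberg, F.~Lesmes, F.~Mor\'an, and J.~P\'erez-Mercader, \emph{Large-scale emergent properties of an autocatalytic reaction-diffusion model subject to noise}, Phys. Rev. E \textbf{68} (2003), 066114.

\bibitem{HMP} S.~L.~Hollis, R.~H.~Martin, and M.~Pierre, \emph{Global existence and boundedness in reaction-diffusion systems}, SIAM J. Math. Anal. \textbf{18} (1987), 744--761.

\bibitem{Hoshino} M.~Hoshino, \emph{Global well-posedness of complex Ginzburg--Landau equation with a space-time white noise}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{54} (2018), 1969--2001.

\bibitem{MS} D.~Milesis and M.~Salins, \emph{Global in time solutions to stochastic reaction-diffusion systems with superlinear reactions satisfying a triangular control of mass}, arXiv:2604.06645 (2026).

\bibitem{MoW} A.~Moinat and H.~Weber, \emph{Space-time localisation for the dynamic $\Phi^4_3$ model}, Comm. Pure Appl. Math. \textbf{73} (2020), 2519--2555.

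\bibitem{MW} J.-C.~Mourrat and H.~Weber, \emph{The dynamic $\Phi^4_3$ model comes down from infinity}, Comm. Math. Phys. \textbf{356} (2017), 673--753.

\bibitem{Pierre} M.~Pierre, \emph{Global existence in reaction-diffusion systems with control of mass: a survey}, Milan J. Math. \textbf{78} (2010), 417--455.

\bibitem{Theewis} E.~Theewis, \emph{Large deviations for stochastic evolution equations beyond the coercive case}, arXiv:2512.19501 (2025).

\bibitem{Watson} N.~A.~Watson, \emph{A theory of subtemperatures in several variables}, Proc. London Math. Soc. (3) \textbf{26} (1973), 385--417.

\end{thebibliography}

\end{document}
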